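\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\dout}{\partial_{\mathrm{out}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title[Instability of Self-Similar Collapse]{Instability of Self-Similar Collapse for Slightly Supercritical Derivative Nonlinear Schr\"odinger Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Simulations of $iu_t+u_{xx}+i|u|^{2\sigma}u_x=0$ with $\sigma>1$ have suggested that generic large solutions collapse self-similarly, with a universal profile which approaches the lump soliton as $\sigma\to1$. We prove that this picture fails for $\sigma$ close to one. We construct profiles near the lump, find their sharp asymptotics, and show that each of them has a complex pair of unstable eigenvalues, of size $(\sigma-1)^{-2/3}|\log(\sigma-1)|$. On both the line and the torus, the data which blow up with such a profile form a meagre subset of $H^2$. This is the opposite of what happens for the slightly supercritical NLS and generalized KdV equations.
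\end{abstract}

\maketitle

\section{Introduction}

This paper concerns singularities of the generalized derivative nonlinear Schr\"odinger equation (gDNLS),
\begin{equation}\label{e:gdnls}
iu_t+u_{xx}+i|u|^{2\sigma}u_x=0,\qquad x\in\Omega,
\end{equation}
where $\Omega$ is $\R$ or $\T=\R/2\pi\mathbb Z$, and $\sigma>1$. The cubic case $\sigma=1$, a model for Alfv\'en waves, is $L^2$-critical and integrable, and its solutions are global \cite{BP,BP2,HKNV}. For $\sigma>1$ the equation is $L^2$-supercritical.

Local well-posedness in $H^2$ was proved by Ambrose and Simpson on the torus \cite{AS}, and by Hayashi and Ozawa on the line \cite{HO}. Hayashi, Ozawa, and Visciglia showed that small periodic solutions are global \cite{HOV}, as conjectured in \cite{AS}. One of the aims of \cite{AS} was to begin the justification of the large-data simulations of Liu, Simpson, and Sulem \cite{LSS}. Those simulations led to the following picture: for $\sigma>1$, generic large solutions blow up, and near the singularity they approach, up to symmetries, a self-similar solution
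\begin{equation}\label{e:ss}
u_Q=L^{-\eps}e^{is}Q(x/L),\qquad L=\sqrt{2a(T-t)},\quad s=-\frac{\log L}{a},\quad \eps=\frac1{2\sigma},
\end{equation}
in which $a>0$ and $Q$ depend on $\sigma$ but not on the data. Here $Q$ is a \emph{profile}, by which we mean a solution of
\begin{equation}\label{e:profile}
Q''-Q+ia(\eps Q+yQ')+i|Q|^{2\sigma}Q'=0
\end{equation}
with the finite-energy behavior
\begin{equation}\label{e:tails}
|y|^{\eps}|Q|\to A_\pm>0,\qquad Q'=O(|y|^{-1-\eps})\qquad\text{as }y\to\pm\infty.
\end{equation}

For related equations, this picture has been proved just above the critical power. Self-similar blowup near the ground state is stable for the slightly supercritical NLS equation, by work of Merle, Rapha\"el, and Szeftel \cite{MRS}. The profiles were constructed in \cite{BMR}, and Li proved their asymptotic stability \cite{Li}. For the generalized KdV equation, the profiles are due to Koch \cite{Koch} and the stability to Lan \cite{Lan}. We know of no earlier theorem on the stability or instability of \eqref{e:ss}.

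The limit $\sigma\to1$ in \eqref{e:profile} was studied numerically and by formal asymptotics by Cher, Simpson, and Sulem \cite{CSS}. Throughout, we write
\[
\delta=\sigma-1,\qquad \ell=\log(1/\delta).
\]
They found that $|Q|$ has a single maximum, at a point $y_0=-b/a$, near which $Q$ approaches the algebraic soliton, or lump, of the cubic equation. They predicted that $2-b\propto\delta^2$ and $a\propto\delta^{\gamma}$ with $\gamma\approx3.2$, with $A_-^2$ of order $\delta$ and $A_+$ exponentially small.

We work with a class that contains this regime with a wide margin. For small $\eta>0$, we call $Q$ an \emph{$\eta$-lump profile} if $|Q|^2$ has exactly one critical point $y_0=-b/a$ in $[-2/a,2/a]$, and
\begin{equation}\label{e:class}
a+|2-b|+(\delta+A_-^2+A_+^2)\,|\log a|\le\eta.
\end{equation}
We first show that this class is nonempty and rigid.

\begin{theorem}\label{t:profile}
Let $\eta>0$. For every $\sigma>1$ sufficiently close to one, an $\eta$-lump profile exists. Furthermore, as $\eta\to0$, uniformly over all $\eta$-lump profiles,
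\begin{equation}\label{e:laws}
a\sim\frac{32\pi^3}{3}\,\frac{\delta^3}{\ell},\qquad 2-b\sim4\pi^2\delta^2,\qquad A_-^2\asymp\delta,\qquad A_+\le e^{-c/a},
\end{equation}
and, up to a constant phase, $Q(y_0+x)\to\sqrt8\,e^{ix}/(1+2ix)$ locally uniformly.
\end{theorem}

This confirms the prediction of \cite{CSS} for $b$, and replaces the fitted exponent $3.2$ by a cube with a logarithmic correction.

To discuss stability, write $u=L^{-\eps}e^{is}v(s,x/L)$ and linearize at $v=Q$, regarding the result as a real system. We call $\lambda\in\C$ an \emph{eigenvalue} if this system has a solution $e^{a\lambda s}\psi(y)=L^{-\lambda}\psi(y)$ with $0\ne\psi\in L^2(\R;\C^2)$. Changing the phase, the blowup point, or the blowup time produces harmless modes with $\lambda=0,1,2$. Our main result is that there are others.

\begin{theorem}\label{t:spectral}
There exists $\eta_0>0$ such that every $\eta_0$-lump profile has a pair of nonreal eigenvalues $\lambda_\pm$ with $\Re\lambda_\pm>2$. As $\eta\to0$, uniformly over all $\eta$-lump profiles,
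\begin{equation}\label{e:lambda}
\lambda_\pm\sim\Big(\frac{3}{16\pi^2}\Big)^{1/3}e^{\pm i\pi/3}\,\frac{\ell}{\delta^{2/3}}.
\end{equation}
\end{theorem}

Although $u_Q$ has infinite mass, this instability passes to the solutions of \cite{AS,HO}. For $\gamma=(L,z,\theta)$, let $R_\gamma f(y)=L^{\eps}e^{-i\theta}f(z+Ly)$. On the torus, norms of rescaled functions are taken over $|y|\le\pi/L$. We say that $u\in C([0,T);H^2(\Omega))$ \emph{blows up with profile $Q$} if, for some fixed $z$ and $\theta$, and with $L$ and $s$ as in \eqref{e:ss},
\begin{equation}\label{e:converge}
\lim_{t\to T}\|R_{\gamma(t)}u(t)-Q\|_{W^{1,\infty}}=0,\qquad\gamma(t)=(L,z,\theta+s).
\end{equation}
The distance to the concentrated copies of $Q$ is measured by
\[
\dist_Q(f)=\inf_\gamma\big(L+\|R_\gamma f-Q\|_{W^{1,\infty}}\big).
\]

\begin{theorem}\label{t:nonlinear}
Let $\Omega=\R$ or $\T$, and fix $\sigma>1$.
\begin{enumerate}
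\item[(i)] For every $\eta_0$-lump profile $Q$ there exists $\epsilon_Q>0$ with the following property. If $u$ blows up with profile $Q$ at time $T$, and $t_0<T$, then $u(0)$ is a limit in $H^2(\Omega)$ of data whose solutions satisfy $\dist_Q(\tilde u(t))>\epsilon_Q$ at some time $t>t_0$.
\item[(ii)] The set of data whose solution blows up with some $\eta_0$-lump profile is meagre in $H^2(\Omega)$. In particular, it has empty interior.
\end{enumerate}
\end{theorem}

Thus the collapse described in \cite{LSS,CSS} is neither stable nor generic when $\sigma$ is close to one. The time-dependent computations of \cite{LSS} have $\sigma\ge1.1$, and our range of $\sigma$ is not explicit, so there is no conflict with those particular runs.

The profile is a soliton sitting in a potential barrier and leaking mass through its left edge. We construct it by matching across turning points, following the general plan of \cite{SS,BMR} for NLS and of the formal analysis in \cite{CSS}, where the momentum balance is also used to determine $b$. The spectral problem is very degenerate, since the new eigenvalues are produced by the small leak and lie among those of the symmetries. We interpolate the three exact symmetry modes by a quadratic polynomial in $\lambda$, and use this polynomial as a trial function. It builds in the necessary cancellations, and reduces the problem to a $2\times2$ determinant whose limit can be computed. The nonlinear result follows from an invariant cone argument in $L^2$, where no derivative is lost.

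Section 2 contains identities and the analysis outside the barrier. Theorems \ref{t:profile}, \ref{t:spectral}, and \ref{t:nonlinear} are proved in Sections 3, 4, and 5. Section 6 explains the mechanism and lists what remains open.

\section{Preliminary Results}

In Sections 2--4 we argue along arbitrary sequences with
\[
\delta\to0,\qquad a\to0,\qquad a^\delta\to1.
\]
The symbols $o(1)$ and $\sim$ refer to such a sequence. The constants $c,C>0$, and those implicit in $\lesssim$ and $\asymp$, are uniform along it. We set
\begin{gather*}
s_c=\tfrac12-\eps,\qquad\beta=2as_c\sim a\delta,\qquad k=-\tfrac12ay,\qquad V=1-k^2,\\
y_\pm=\pm2/a,\qquad I=[y_-,y_+],\qquad\varpi=(|V|+a^{2/3})^{1/2}.
\end{gather*}
We call $I$ the barrier, and write $\dout=\pm\partial_y$ at $y_\pm$. For $\Phi=e^{iay^2/4}Q$, equation \eqref{e:profile} becomes
\begin{equation}\label{e:Phi}
\Phi''-V\Phi-\tfrac i2\beta\Phi+|\Phi|^{2\sigma}(i\Phi'-k\Phi)=0.
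\end{equation}
The lump $\phi(x)=\sqrt8/(1+2ix)$ solves this with $\sigma=k=1$ and $V=\beta=0$.

Define
\begin{gather*}
\rho=|\Phi|^2,\qquad w=\frac{\rho^\sigma}{\sigma+1},\qquad g=\frac{\Phi'}{\Phi}=p+iq,\\
F=\rho(2q+w),\qquad H=|\Phi'|^2-V\rho-k\rho w.
\end{gather*}
Direct calculation from \eqref{e:Phi} gives
\begin{gather}
F'=\beta\rho,\qquad H'=\beta\rho q-a\rho(k-\tfrac12w),\label{e:flux}\\
p'=V-p^2+q^2+\rho^\sigma(q+k),\qquad p^2=V+kw-q^2+H/\rho.\label{e:riccati}
\end{gather}
Combining these, we also have
\begin{equation}\label{e:more}
p'=\sigma w(k+q)+\frac{qF-H}{\rho},\qquad(H+kF)'=-2a\eps\rho(q+k).
\end{equation}

To linearize, identify $\C$ with $\R^2$, let $J$ be the matrix of multiplication by $i$, and complexify. The dot product is extended bilinearly to $\C^2$. Complex quantities attached to the profile, such as $\Phi$ and $g$, act on $\C^2$ with $i$ replaced by $J$, while the spectral parameter $\Lambda=a\lambda$ is a scalar. In the gauge of \eqref{e:Phi}, the eigenvalue equation is $\cT_\Lambda\psi=0$, where
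\begin{equation}\label{e:T}
\begin{split}
\cT_\Lambda\psi={}&-\psi''+V\psi-(\Lambda-\tfrac12\beta)J\psi+k\rho^\sigma\psi+2\sigma k\rho^{\sigma-1}(\Phi\cdot\psi)\Phi\\
&-\rho^\sigma J\psi'-2\sigma\rho^{\sigma-1}(\Phi\cdot\psi)J\Phi'.
\end{split}
\end{equation}
Since $(\Phi\cdot\psi)(J\Phi'\cdot\varphi)-(\Phi\cdot\varphi)(J\Phi'\cdot\psi)=\frac12\rho'\,J\psi\cdot\varphi$, we have the Green identity
\begin{equation}\label{e:green}
\begin{gathered}
\cT_\Lambda\psi\cdot\varphi-\psi\cdot\cT_{\beta-\Lambda}\varphi=-\cW(\psi,\varphi)',\\
\cW(\psi,\varphi)=\psi'\cdot\varphi-\psi\cdot\varphi'+\rho^\sigma J\psi\cdot\varphi.
\end{gathered}
\end{equation}

Inside the barrier, decay is measured by the distance $\Delta(y,z)=|\int_y^z\varpi|$.

\begin{lemma}\label{l:weight}
For $y,z\in I$ we have $\varpi(z)^3\le\varpi(y)^3(1+\frac32\Delta(y,z))$. Consequently, for fixed $c>0$ and $m\in\R$,
\[
\int_Ie^{-c\Delta(y,z)}\varpi(z)^m\,dz\lesssim\varpi(y)^{m-1}.
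\]
\end{lemma}

\begin{proof}
The first claim follows from $|(\varpi^3)'|\le\frac32a\varpi$ and $a\le\varpi^3$. For the second, use $\Delta$ as the variable of integration, and apply the first claim in both directions.
\end{proof}

Next we replace the exterior of $I$ by boundary conditions. Let $\cA(\zeta)=\Ai(e^{-i\pi/3}\zeta)/\Ai(0)$, so that $\cA''=-\zeta\cA$, and put $n=\cA'/\cA$. The number $n_0=n(0)$ is a positive multiple of $e^{2\pi i/3}$, so
\[
\Re n_0<0<\Im n_0.
\]
We write $\hat\Lambda=a^{-2/3}\Lambda$. The matrix $n(J\hat\Lambda)$ is defined by the Taylor series of $n$, with $i$ replaced by $J$ in the coefficients.

\begin{lemma}\label{l:exterior}
Fix one of the half-lines $\pm y\ge2/a$. Let $c_\pm>0$, let $\alpha=c_\pm^{2\sigma}a^{-2/3}$, and assume that $\nu=a^{1/3}+\alpha|\log a|$ is small.
\begin{enumerate}
\item[(i)] On this half-line there is a solution of \eqref{e:profile}, \eqref{e:tails}, depending continuously on $(a,c_\pm)$, with $A_\pm^{2\sigma}\asymp\alpha$ and
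\[
|\Phi|=c_\pm(1+O(\nu)),\qquad\dout\Phi=a^{1/3}(n_0+O(\nu))\Phi\qquad\text{at }y_\pm.
\]
Up to a phase, every solution with $A_\pm^2|\log a|$ small is of this form.
\item[(ii)] Let $\Re\Lambda>a$ and $|\hat\Lambda|\le c$. There is a matrix
\[
N_\pm(\Lambda)=a^{1/3}\big(n(J\hat\Lambda)+O(\nu)\big),
\]
holomorphic in $\Lambda$, such that every solution of $\cT_\Lambda\psi=0$ with $\dout\psi=N_\pm\psi$ at $y_\pm$ is square integrable on the half-line.
\end{enumerate}
\end{lemma}

\begin{proof}
Reflection changes only the sign of the nonlinearity, which will play no role. So let $y\ge y_+$, and put $r=ay/2$. For $\Re\Lambda\ge0$ and $|\hat\Lambda|\le c$, set $\omega=1-i(\Lambda-\beta/2)$. We use Langer's approximation \cite[Ch.~11]{Olver}:
\[
\Psi_\Lambda=(\zeta')^{-1/2}\cA(\zeta),\quad\zeta=\Big(\frac\omega a\Big)^{2/3}Z\Big(\frac r{\sqrt\omega}\Big),\quad Z(t)=\Big(3\int_1^t\sqrt{\tau^2-1}\,d\tau\Big)^{2/3}.
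\]
The function $Z$ is analytic for $|t|>1-c$, $|\arg t|<c$, with $|Z'|\asymp|t|^{1/3}$ and $Z'(1)=2$. Since $\zeta(\zeta')^2=r^2-\omega$,
\[
\Psi_\Lambda''+(r^2-\omega)\Psi_\Lambda=\mathcal E\Psi_\Lambda,\qquad\mathcal E=(\zeta')^{1/2}\big((\zeta')^{-1/2}\big)''=O(a^2r^{-2}).
\]
The values of $\zeta$ lie in the union of the unit disc and the sector $|\arg\zeta|\le\pi/4$. Expanding $\sqrt{r^2-\omega}$ where $r-1\ge a^{2/3}$, we find
\[
\Im\tfrac23\zeta^{3/2}=(\Re\lambda-s_c)\operatorname{arcosh}r+O(1).
\]
The asymptotics of $\Ai$ therefore give
\begin{equation}\label{e:langer}
\begin{gathered}
|\Psi_\Lambda|\asymp\varpi^{-1/2}r^{s_c}e^{-\Re\lambda\,\operatorname{arcosh}r},\qquad\Psi_\Lambda'/\Psi_\Lambda=ir+O(1/r),\\
(\Psi_\Lambda'/\Psi_\Lambda)(y_+)=a^{1/3}\big(n(i\hat\Lambda)+O(a^{1/3})\big).
\end{gathered}
\end{equation}
A constant multiple of $\Ai(e^{i\pi/3}\zeta)/\cA(\zeta)$ is a primitive of $\Psi_\Lambda^{-2}$. Hence the kernel $\mathcal K(y,z)=\Psi_\Lambda(z)^2\int_y^z\Psi_\Lambda^{-2}$ satisfies
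\[
|\mathcal K|+\varpi(y)^{-1}|\partial_y\mathcal K|\lesssim\varpi(z)^{-1}(z/y)^{2s_c},\qquad z\ge y.
\]
With $\|h\|_*=\sup(|h|+r^2\varpi^{-1}|h'|)$, integration yields
\begin{equation}\label{e:volterra}
|S|\le\frac{a^2}{r^2}+\frac{\alpha a}{r\varpi}\quad\Longrightarrow\quad\Big\|\int_y^\infty\mathcal K(y,z)S(z)\,dz\Big\|_*\lesssim\nu.
\end{equation}

For (i), put $\Phi=c_+\Psi_0h/\Psi_0(y_+)$. Equation \eqref{e:Phi} holds if
\[
h=1+\int_y^\infty\mathcal KS\,dz,\qquad S=-\mathcal Eh-i|\Phi|^{2\sigma}\big(h'+(\Psi_0'/\Psi_0-ir)h\big).
\]
On the ball $\|h-1\|_*\le\frac12$ we have $|\Phi|^{2\sigma}\asymp\alpha a/\varpi$, by \eqref{e:langer} and $a^\delta\to1$. So \eqref{e:volterra} gives a contraction, whose fixed point satisfies $\|h-1\|_*\lesssim\nu$ and has the stated properties. Conversely, under \eqref{e:tails} the quotient $h=\Phi/\Psi_0$ has finite norm and $\Psi_0^2h'\to0$. After normalizing its limit at infinity, it solves the same integral equation. By \eqref{e:volterra} it lies in the ball on some half-line $y\ge Y$, so it is the fixed point.

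For (ii), write the components of $\psi$ in the two eigenspaces of $J$ as $\Psi_\Lambda h_1$ and $\overline{\Psi_{\bar\Lambda}}\,h_2$. The two prefactors have comparable moduli. We obtain a linear system of the same form for $h=(h_1,h_2)$, with arbitrary $h(\infty)\in\C^2$, and \eqref{e:volterra} gives $\|h-h(\infty)\|_*\lesssim\nu|h(\infty)|$. The claim now follows from \eqref{e:langer}.
\end{proof}

\section{Existence and asymptotics of the profiles}

We solve \eqref{e:Phi} inward from each end of $I$. Let $y_e$ be one of $y_\pm$, and let $\Phi$ be a solution with
\begin{equation}\label{e:data}
0<w=o(a^{2/3}),\qquad\dout\Phi=a^{1/3}(n_0+o(1))\Phi\qquad\text{at }y_e.
\end{equation}
A dot denotes the derivative in the inward direction, and $P=\dot\rho/2\rho=\mp p$.

\medskip
\noindent{\bf Step 1:} Growth through the barrier.

\begin{lemma}\label{l:growth}
Let $I'\subset I$ be an interval with endpoint $y_e$, at distance at least $2a^{-1/3}$ from $-y_e$. Assume that on $I'$ we have $w\le\frac12$, and $w=o(a^{2/3})$ wherever $k\le\frac34$. Then on $I'$,
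\begin{gather}
P\asymp(\varpi^2+w)^{1/2},\qquad|F|\lesssim a\rho/\varpi^2,\qquad|H|\lesssim a\rho/\varpi,\label{e:growth}\\
p^2=V+kw-\tfrac14w^2+O\big(a\varpi^{-3}(\varpi^2+w)\big).\label{e:quad}
\end{gather}
\end{lemma}

\begin{proof}
In the variable $t=a^{1/3}|y-y_e|$, continuous dependence gives
\begin{equation}\label{e:airyzone}
\Phi/\Phi(y_e)\to\cA(-t)\qquad\text{in }C^1_{\rm loc}.
\end{equation}
The modulus of the limit is convex and has positive derivative at $t=0$. Hence $P\asymp a^{1/3}$ for $t\le2$. On the rest of $I'$ we have $V\ge\varpi^2/2$, and \eqref{e:riccati} gives
\[
\dot P\ge V+\rho^\sigma(k-\tfrac14\rho^\sigma)-P^2\ge\tfrac13(\varpi^2+w)-P^2.
\]
Let $P_*=c(\varpi^2+w)^{1/2}$. At a point where $P=P_*$, we have $\dot P_*\le\frac c2\varpi^2+\sigma c^2w<\dot P$ if $c$ is small. Therefore $P\ge P_*$ on $I'$, and
\begin{equation}\label{e:agmon}
\rho(z)\le\rho(y)e^{-c\Delta(y,z)}\qquad\text{for $z$ between $y_e$ and $y$.}
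\end{equation}
The bounds on $F$ and $H$ hold at $y_e$. They extend to $I'$ by integrating \eqref{e:flux} with the help of \eqref{e:agmon} and Lemma \ref{l:weight}; the bound on $F$ comes first, and shows that $q$ is bounded. Inserting $2q=F/\rho-w$ in \eqref{e:riccati} gives \eqref{e:quad}, and with it the upper bound for $P$.
\end{proof}

\noindent{\bf Step 2:} The peak.

\begin{lemma}\label{l:peak}
Assume in addition that at the other endpoint of $I'$ we have $w=\frac12$, $k\to1$, and $Va^{-2/3}\to\infty$. Then the first critical point $y_0$ of $\rho$ is at bounded distance from this endpoint, and is a nondegenerate maximum. Put $x=y-y_0$ and $\mu=V(y_0)^{1/2}$, and normalize $\Phi(y_0)>0$. Then $\Phi\to\phi$ in $C^1$ for bounded $x$. Between $y_e$ and $y_0$,
\begin{gather}
|\Phi|+\jx|\Phi'|\lesssim\jx^{-1}e^{-c\mu|x|},\label{e:decay}\\
\mu^{-1}\Phi(y_0+\xi/\mu)\to-i\sqrt2/\sinh\xi\quad\text{locally uniformly in }\xi\ne0.\label{e:sinh}
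\end{gather}
For $y_e=y_\pm$, we have
\begin{equation}\label{e:balance}
\begin{split}
F(y_0)-F(y_\pm)&=\mp a\delta\,(2\pi+o(1)),\\
H(y_0)-H(y_\pm)&=\mp a\,\big(2\mu-4\pi\delta+o(\mu+\delta)\big).
\end{split}
\end{equation}
Finally, if $y_e=y_-$, then the hypothesis $Va^{-2/3}\to\infty$ is automatic, and
\begin{equation}\label{e:tunnel}
\log\frac{\mu^2}{\rho(y_-)}\sim\frac{4\mu^3}{3a}.
\end{equation}
\end{lemma}

\begin{proof}
The hypothesis is automatic on the left because of \eqref{e:airyzone}. Where $w=\frac12$, Lemma \ref{l:growth} gives $p^2\to\frac7{16}$ and $q\to-\frac14$. These are the Cauchy data of $\phi$ at $x^2=\frac74$, so the statements about bounded $x$ follow from continuous dependence. Note that $\mu\to0$, $\mu^3/a\to\infty$, and $\mu^\delta\to1$.

Fix $K\ge1$. For $|x|\le K/\mu$ we have $V\sim\mu^2$, so on this part of $I'$, \eqref{e:quad} shows that $W=w^{-1/2}$ satisfies
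\[
|W'|=(1+o(1))\big(1+\mu^2W^2-\tfrac14W^{-2}\big)^{1/2}.
\]
Thus $W\asymp\jx$, with constants depending on $K$, and $\rho^\delta\to1$ there. At $x=\xi/\mu$ we get $\mu W\to\sinh|\xi|$ and $P/\mu\to\coth|\xi|$. The phase of $\Phi$ varies on $R\le|x|\le K/\mu$ by at most $\int|q|\lesssim R^{-1}+o(1)$, and \eqref{e:sinh} follows. The concavity of $V$ gives $\Delta(y,y_0)\gtrsim\mu|x|$. Together with \eqref{e:agmon} and $|g|\lesssim\varpi+\sqrt w$, this gives \eqref{e:decay}.

By dominated convergence, the integrals of $\rho$ and $\rho q$ between $y_e$ and $y_0$ tend to $2\pi$ and $-2\pi$. In view of \eqref{e:flux}, \eqref{e:balance} will follow from
\begin{equation}\label{e:momentum}
\int\rho(k-\tfrac12w)=-2\mu+2\pi\delta+o(\mu+\delta).
\end{equation}
The region $|x|\ge K/\mu$ contributes $O(\mu e^{-cK})$. In the remaining region, \eqref{e:more} and \eqref{e:growth} give
\[
\rho(k-\tfrac12w)=\frac{\sigma+1}{\sigma}\rho^{-\delta}p'+O\Big(\frac a\mu+\frac{aw}{\mu^2}\Big).
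\]
The error has integral $O(Ka/\mu^2)=o(\mu)$. Integrating by parts, and using $\int_0^\infty16x^2(1+4x^2)^{-2}dx=\pi/2$,
\[
\int\rho^{-\delta}p'=\big[\rho^{-\delta}p\big]+2\delta\int\rho^{-\delta}p^2=-\mu\coth K+\pi\delta+o(\mu+\delta).
\]
Letting $K\to\infty$ proves \eqref{e:momentum}.

Lastly, \eqref{e:quad} gives $|p-\sqrt V|\lesssim\sqrt w+(a/\varpi)^{1/2}$ on $[y_-,y_0-1/\mu]$. The integral of this error is $O((\mu^3/a)^{1/2})$, and that of $2\sqrt V$ is asymptotic to $4\mu^3/3a$. This proves \eqref{e:tunnel}.
\end{proof}

\noindent{\bf Step 3:} The asymptotic laws.

Consider a sequence of $\eta$-lump profiles with $\eta\to0$. Lemma \ref{l:exterior} gives \eqref{e:data} at both ends. In particular $p(y_-)>0>p(y_+)$, so $\rho$ increases on $[y_-,y_0]$, decreases on $[y_0,y_+]$, and has no zero in $I$. By Lemma \ref{l:growth}, $w$ must reach $\frac12$ before $y_0$. Since $k(y_0)=b/2\to1$, Lemma \ref{l:peak} applies on the left.

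Convergence to $\phi$ and monotonicity show that $w=o(1)$ on the part of $I$ where $k\le0.9$. By \eqref{e:riccati}, $p'\ge0.18-p^2$ where $0\le k\le0.9$. If $p>-0.3$ at a point with $0.75\le k\le0.9$, then $p$ would vanish within distance $4$, which is excluded. So $p\le-0.3$ on an interval of length $0.3/a$, and
\begin{equation}\label{e:right}
\rho\le e^{-c/a}\qquad\text{on }I\cap\{k\le\tfrac34\}.
\end{equation}
Thus both lemmas also apply on the right, and $F(y_+)$ and $H(y_+)$ are $O(e^{-c/a})$.

We have $|F(y_-)|\asymp a^{1/3}\rho(y_-)$ and $H(y_-)=O(a^{1/3}|F(y_-)|)$. By \eqref{e:tunnel}, $\rho(y_-)\ge e^{-o(1/a)}$, so the terms at $y_+$ are negligible in comparison with $F(y_-)$. The first line of \eqref{e:balance} now gives
\begin{equation}\label{e:Gamma}
\Gamma:=2\Im n_0\,a^{1/3}\rho(y_-)\sim-F(y_-)\sim4\pi a\delta.
\end{equation}
The second line then gives $\mu\sim2\pi\delta$. Since $\rho(y_-)\asymp\delta a^{2/3}$, the left side of \eqref{e:tunnel} equals $\ell+\frac23\log(\mu^3/a)+O(1)$. Therefore
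\begin{equation}\label{e:mu}
\mu\sim2\pi\delta,\qquad\mu^3/a\sim\tfrac34\ell.
\end{equation}
As $2-b\sim\mu^2$, these relations and Lemma \ref{l:exterior} prove \eqref{e:laws}. The convergence of $Q$ follows from that of $\Phi$.

\medskip
\noindent{\bf Step 4:} Existence.

Let $\delta\to0$, take parameters $(s_1,s_2,s_3)\in[\pi,3\pi]\times[2\pi,6\pi]\times[-1,1]$, and define $a$ and $c_-$ by
\[
a=\frac{4(s_1\delta)^3}{3\ell},\qquad2\Im n_0\,a^{1/3}c_-^2=s_2a\delta.
\]
Let $\Phi^-$ be the left solution of Lemma \ref{l:exterior}. As long as $w\le\frac12$ and $k>\frac34$, \eqref{e:agmon} forces $\Delta(y_-,y)\lesssim\ell$. Hence $w$ reaches $\frac12$ at a point where $k\to1$. Lemma \ref{l:peak} gives a peak $y_0^-$, and \eqref{e:tunnel} gives $\mu_-\sim s_1\delta$.

Next let $\Phi_\circ$ solve the linear part of \eqref{e:Phi}, with $\Phi_\circ=1$ and $\Phi_\circ'=a^{1/3}n_0$ at $y_+$. Lemma \ref{l:growth} holds for it with $w=0$. Let $\Phi^+$ be the right solution of Lemma \ref{l:exterior} with
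\[
c_+=\mu_-e^{s_3\sqrt\ell}/|\Phi_\circ(y_0^-)|.
\]
Note that $c_+|\Phi_\circ|\le e^{-c/a}$ on $I\cap\{k\le\frac34\}$. While Lemma \ref{l:growth} applies to $\Phi^+$, the Wronskian of $\Phi^+$ and $\Phi_\circ$ has derivative $O(w|\Phi^+\Phi_\circ|)$. By \eqref{e:agmon} and Lemma \ref{l:weight}, their logarithmic derivatives satisfy
\[
|g-g_\circ|\lesssim a^{1/3}e^{-c\Delta(y,y_+)}+\frac w\varpi,\qquad\int_y^{y_+}|g-g_\circ|\lesssim1+\frac{w(y)}{\varpi(y)^2}.
\]
A continuity argument now shows that the hypotheses of Lemma \ref{l:growth} hold, and $|\Phi^+|\asymp c_+|\Phi_\circ|$, up to the first point $y_*$ where $w=\varpi^2$. Where $V\gg a^{2/3}$, the inward logarithmic derivative of $|\Phi_\circ|/\varpi$ is comparable to $\varpi$. Hence
\[
|y_*-y_0^-|\lesssim\sqrt\ell/\mu_-,\qquad\text{and}\qquad\pm(y_*-y_0^-)\gtrsim\sqrt\ell/\mu_-\quad\text{if }s_3=\pm1.
\]
At such distances from $y_0^-$ we have $V\sim\mu_-^2$. Since $P\gtrsim\sqrt w$, the value $w=\frac12$ is reached within a further distance $O(1/\mu_-)$. So Lemma \ref{l:peak} gives a peak $y_0^+$, with $\mu_+\sim\mu_-$.

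The two peaks are nondegenerate, and so depend continuously on the parameters. Evaluating each solution at its own peak, \eqref{e:balance} gives
\[
H^--H^+=a\delta(4s_1-8\pi+o(1)),\qquad F^--F^+=a\delta(4\pi-s_2+o(1)).
\]
These two functions and $y_0^+-y_0^-$ have opposite signs on the three respective pairs of opposite faces of the parameter box. By the Poincar\'e--Miranda theorem they have a common zero.

There, both solutions have $p=0$ at the same point, and the same $F$ and $H$. With $p=0$ and $F$ fixed, $H$ is a function of $\rho$ which is $C^1$-close to $\rho^3/16-\rho^2/2$ near $\rho=8$, and hence is injective there. So $\rho$ and $q$ also agree, and the two solutions join after a rotation. The resulting profile has one critical point in $I$, and the left side of \eqref{e:class} is $O(\delta\ell)$. This completes the proof of Theorem \ref{t:profile}.

\section{Spectral instability}

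We now prove Theorem \ref{t:spectral}. Take a sequence of $\eta$-lump profiles with $\eta\to0$, and keep the notation of Lemma \ref{l:peak}. Let
\[
\lambda=\delta^{-2/3}\ell\,z,
\]
where $z$ varies in a compact subset of $\{\Re z>0\}$. By Section 3,
\begin{equation}\label{e:sizes}
\begin{gathered}
\mu\asymp\delta,\qquad a\asymp\delta^3/\ell,\qquad\Gamma\asymp\delta^4/\ell,\qquad\nu\lesssim\delta\ell,\\
|\Lambda|\asymp\delta^{7/3},\qquad|\hat\Lambda|\asymp\delta^{1/3}\ell^{2/3}.
\end{gathered}
\end{equation}
Also $k_0:=k(y_0)=1-O(\delta^2)$ and $y_0-y_-\sim\mu^2/a$.

On $X=H^1(I;\C^2)$, define a norm and a bilinear form by
\begin{gather*}
\|\psi\|^2=\int_I|\psi'|^2+(\varpi^2+\jx^{-2})|\psi|^2,\\
\cB(\psi,\varphi)=\int_I\big(\psi'\cdot\varphi'+(\cT_\Lambda\psi+\psi'')\cdot\varphi\big)-\sum_\pm(N_\pm\psi\cdot\varphi)(y_\pm).
\end{gather*}
Sobolev's inequality on intervals of length $1/\varpi$ gives
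\begin{equation}\label{e:trace}
\varpi(y)|\psi(y)|^2\lesssim\|\psi\|^2.
\end{equation}
By Lemma \ref{l:exterior}, $\lambda$ is an eigenvalue as soon as $\cB(\psi,\cdot)=0$ for some nonzero $\psi\in X$.

\medskip
\noindent{\bf Step 1:} Invertibility up to two directions.

Let $X_0$ consist of those $\psi\in X$ with $\int_{|x|<1}\psi\cdot J\phi=\int_{|x|<1}\psi\cdot\phi'=0$.

\begin{lemma}\label{l:inverse}
For every bounded linear functional $f$ on $X_0$ there is a unique $\chi\in X_0$ with $\cB(\chi,\cdot)=f$ on $X_0$, and $\|\chi\|\lesssim\|f\|$.
\end{lemma}

\begin{proof}
We first claim that for some fixed $R$,
\begin{equation}\label{e:garding}
\Re\cB(\psi,\bar\psi)\ge c\|\psi\|^2-C\int_{|x|<R}|\psi|^2.
\end{equation}
This holds for $\int|\psi'|^2+V|\psi|^2$, by Hardy's inequality and by Poincar\'e's inequality near $y_\pm$. The boundary terms have nonnegative real part, since $\Re n_0<0$. The terms of \eqref{e:T} containing $k$ are nonnegative where $k\ge0$, and are exponentially small elsewhere. The term containing $\Lambda$ is $o(\|\psi\|^2)$. By \eqref{e:decay}, the last two terms are bounded by $\jx^{-2}|\psi||\psi'|+\jx^{-3}|\psi|^2$, which can be absorbed. This proves \eqref{e:garding}.

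The problem is therefore Fredholm of index zero, and it suffices to prove the estimate. If it fails, there are $\psi\in X_0$ with $\|\psi\|=1$ and $\cB(\psi,\cdot)\to0$ on $X_0$. By \eqref{e:garding}, a subsequence has a nonzero local limit $\psi_*$, with $\psi_*'$ and $\psi_*/\jx$ in $L^2(\R)$. It satisfies the two constraints, and
\[
\cT_*\psi_*=\mathbf 1_{|x|<1}(c_1J\phi+c_2\phi'),
\]
where $\cT_*$ is the limiting operator at the lump. This operator annihilates $J\phi$ and $\phi'$. By \eqref{e:green}, $\cW(\psi_*,J\phi)$ and $\cW(\psi_*,\phi')$ are locally constant for $|x|>1$. They are also integrable, so they vanish there. Integrating \eqref{e:green} gives $c_1=c_2=0$.

Now $\cW$ is a symplectic form on the four-dimensional space of solutions of $\cT_*\psi=0$. The plane spanned by $J\phi$ and $\phi'$ is Lagrangian, and $\psi_*$ is $\cW$-orthogonal to it. So $\psi_*$ lies in this plane, and the constraints force $\psi_*=0$, a contradiction.
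\end{proof}

\noindent{\bf Step 2:} Interpolating the symmetry modes.

Differentiating \eqref{e:ss} in phase, space, and time gives
\[
e_0=J\Phi,\qquad e_1=\Phi'+kJ\Phi,\qquad e_t=e_0+a(\eps\Phi+ye_1),
\]
which satisfy $\cT_0e_0=\cT_ae_1=\cT_{2a}e_t=0$. Put $e_2=\eps\Phi+xe_1$, so that $e_t=e_0-2k_0e_1+ae_2$, and define
\begin{equation}\label{e:E}
\begin{split}
E_\lambda&=\tfrac12(\lambda-1)(\lambda-2)e_0-\lambda(\lambda-2)k_0e_1-\tfrac12\lambda(\lambda-1)e_t\\
&=e_0+\lambda(k_0e_1-e_0)-\tfrac12a\lambda(\lambda-1)e_2.
\end{split}
\end{equation}
Since $\cT_\Lambda=\cT_0-\Lambda J$, we have the exact identities
\[
\cT_\Lambda e_0=\Lambda\Phi,\qquad\cT_\Lambda E_\lambda=\kappa Je_2,\qquad\kappa=\tfrac12a^2\lambda(\lambda-1)(\lambda-2).
\]
Here $|\kappa|\asymp\delta^4\ell$. We normalize by setting
\[
U_0=\frac{\mu^{1/2}}{\Lambda}e_0,\qquad U_1=-\frac{\mu^{3/2}}{\kappa}E_\lambda,\qquad G_0=\mu^{1/2}\Phi,\qquad G_1=-\mu^{3/2}Je_2.
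\]
A star indicates that $\Lambda$ is replaced by $\Lambda^*=\beta-\Lambda$; thus $\kappa^*\sim-\kappa$. Then
\begin{equation}\label{e:G}
\cT_\Lambda U_j=\cT_{\Lambda^*}U_j^*=G_j,\qquad|G_j|\lesssim\mu^{1/2}\jx^{-1}e^{-c\mu|x|}.
\end{equation}
In particular, the functionals $\langle G_j,\varphi\rangle=\int_IG_j\cdot\varphi$ are uniformly bounded on $X$. For bounded $x$, we have $e_0\to J\phi$ and $(E_\lambda-e_0)/\lambda\to\phi'$. So each of the pairs $U_0,U_1$ and $U_0^*,U_1^*$ spans a complement of $X_0$.

By \eqref{e:right}, these functions and their derivatives are $O(e^{-c/a})$ at $y_+$, and we omit the resulting terms below. At $y_-$, let $D_j=\dout U_j-N_-U_j$.

\begin{lemma}\label{l:defect}
At $y_-$, each of $\varphi=e_0,E_\lambda,E_{\lambda^*}$ satisfies
\begin{equation}\label{e:edge}
\varphi=(J+O(\delta^{1/4}))\Phi,\qquad\dout\varphi=a^{1/3}(n_0J+O(\delta^{1/4}))\Phi.
\end{equation}
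Moreover,
\begin{equation}\label{e:defect}
|D_j|\lesssim\delta^{-3/2}\ell^{\,j+2/3}a^{1/3}|\Phi(y_-)|.
\end{equation}
\end{lemma}

\begin{proof}
At $y_-$ we have $k=1$, $V=0$, $g=-a^{1/3}(n_0+O(\delta\ell))$, and, by \eqref{e:Phi}, $g'=-g^2+O(\delta a^{2/3})$. Hence $e_0$ and $e_1=(g+Jk)\Phi$ satisfy \eqref{e:edge} with errors $O(\delta\ell)$, and
\[
|\dout e_j-N_-e_j|\lesssim|\hat\Lambda|a^{1/3}|\Phi|,\qquad j=0,1.
\]
This gives the bound on $D_0$.

Write $E_\lambda=m\Phi+(1-k_0)\lambda(\lambda-2)e_1$. The coefficient of $e_1$ is $O(\delta^{2/3}\ell^2)$, so the second term violates the boundary condition by $O(\delta\ell^{8/3})a^{1/3}|\Phi|$. The first term is \eqref{e:E} with $y_0$ replaced by $y_-$:
\[
m=J+\lambda\big(g+J(k-1)\big)-\tfrac12a\lambda(\lambda-1)\big(\eps+(y-y_-)(g+Jk)\big).
\]
Using $\hat\Lambda=a^{1/3}\lambda$, we find at $y_-$ that
\[
m=J-n_0\hat\Lambda+O(\delta\ell),\qquad a^{-1/3}m'=-n_0^2\hat\Lambda-\tfrac12J\hat\Lambda^2+O(\delta\ell).
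\]
With $\zeta=J\hat\Lambda$, this says that
\[
m\Phi=J\big(1+n_0\zeta+O(\delta\ell)\big)\Phi,\qquad\dout(m\Phi)=a^{1/3}J\big(n_0-\tfrac12\zeta^2+O(\delta\ell)\big)\Phi.
\]
The two polynomials agree with $\cA(\zeta)$ and $\cA'(\zeta)$ up to $O(|\hat\Lambda|^3)=O(\delta\ell^2)$. So $m\Phi$ violates the boundary condition by $O(\delta\ell^2)a^{1/3}|\Phi|$. Multiplying by $\mu^{3/2}/|\kappa|\asymp\delta^{-5/2}\ell^{-1}$ gives the bound on $D_1$. The same formulas give \eqref{e:edge}.
\end{proof}

\begin{lemma}\label{l:direct}
For $j,j'\in\{0,1\}$, we have $\cB(U_j,\cdot)=\langle G_j,\cdot\rangle+o(1)$ in the dual of $X$, and $\cB(U_j,U_{j'}^*)\to0$.
\end{lemma}

\begin{proof}
Integration by parts gives $\cB(U_j,\varphi)=\langle G_j,\varphi\rangle+D_j\cdot\varphi(y_-)$. Recall that $a^{1/3}\rho(y_-)\asymp\delta^4/\ell$. By \eqref{e:trace} and \eqref{e:defect}, the boundary term is $O(\delta^{1/2}\ell^2\|\varphi\|)$, which proves the first claim. Since $|U_{j'}^*|\lesssim\delta^{-5/2}\ell^{-1}|\Phi|$ at $y_-$, the boundary term is $O(\ell^{-1/3})$ when $\varphi=U_{j'}^*$.

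For the integrals, \eqref{e:flux} and \eqref{e:more} give
\begin{gather*}
\Phi\cdot e_0=0,\qquad\Phi\cdot e_1=\tfrac12\rho',\qquad\Phi\cdot e_2=Je_2\cdot e_0=\tfrac12(x\rho)'-s_c\rho,\\
Je_2\cdot e_1=\eps\rho(q+k),\qquad Je_2\cdot(e_1-e_0)=-\frac1{2a}\big(H+(k-1)F+ax\rho\big)'.
\end{gather*}
At $y_-$ we have $\rho=O(\delta^3)$, $x\rho=O(\delta^2\ell)$, and $H/a=O(\delta^2)$. Inserting these in \eqref{e:E},
\begin{gather*}
\langle\Phi,e_0\rangle=0,\qquad|\langle\Phi,E_{\lambda^*}\rangle|\lesssim|\lambda|\delta^3+a|\lambda|^2\delta\lesssim\delta^{7/3}\ell,\\
|\langle Je_2,e_0\rangle|\lesssim\delta,\qquad|\langle Je_2,E_{\lambda^*}\rangle|\lesssim\delta+|\lambda|\delta^2\ell\lesssim\delta.
\end{gather*}
After normalization, these become $0$, $O(\delta^{1/3})$, $O(\delta^{2/3})$, and $O(1/\ell)$.
\end{proof}

Using Lemma \ref{l:inverse}, define $\chi_j\in X_0$ by
\[
\cB(U_j-\chi_j,\varphi)=0\qquad\text{for all }\varphi\in X_0.
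\]
Then $\|\chi_j\|\lesssim1$. Also $\cT_\Lambda\chi_j=G_j$ for $|x|>1$, and $\dout\chi_j-N_-\chi_j=D_j$ at $y_-$. The next two steps describe these correctors.

\medskip
\noindent{\bf Step 3:} The correctors on the tail of the soliton.

\begin{lemma}\label{l:gram}
The matrix $\langle G_{j'},\chi_j\rangle$ converges to $\operatorname{diag}(1,\frac32)$.
\end{lemma}

\begin{proof}
Along a subsequence, $\mu^{1/2}\chi_j(y_0+\xi/\mu)$ converges locally in $\xi\ne0$. Let $f_j$ be the component of the limit along the unit vector $-i$ appearing in \eqref{e:sinh}. Then $\int|f_j'|^2+(1+\xi^{-2})|f_j|^2<\infty$. Since
\begin{equation}\label{e:Je2}
-Je_2=(kx-J\eps-Jxg)\Phi
\end{equation}
and $|\Lambda|\ll\mu^2$, passing to the limit in $\cT_\Lambda\chi_j=G_j$ gives
\[
-f_j''+f_j+\frac{6}{\sinh^2\xi}f_j=h_j,\qquad h_j=\frac{\sqrt2\,\xi^j}{\sinh\xi}.
\]
By \eqref{e:G} and the Cauchy--Schwarz inequality, small and large $|\xi|$ contribute uniformly little to $\langle G_{j'},\chi_j\rangle$. So its limit is $\int_\R h_{j'}f_j$. The finite-energy solution $f_j$ is unique, so the off-diagonal entries vanish by parity.

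The homogeneous equation has the solution $\Theta=\cosh\xi/\sinh^2\xi$. For $\xi>0$ this gives $f_j=\Theta\int_0^\xi\Theta(t)^{-2}\int_t^\infty h_j\Theta\,dt$, and so
\[
\int_\R h_jf_j=2\int_0^\infty\Big(\frac1{\Theta(\xi)}\int_\xi^\infty h_j\Theta\Big)^2d\xi.
\]
For $j=0$ this is $\int_0^\infty\cosh^{-2}\xi\,d\xi=1$. For $j=1$, expanding the square, it is
\[
\int_0^\infty\frac{(\xi+e^{-\xi}\sinh\xi)^2}{\cosh^2\xi}\,d\xi=\frac{\pi^2}{12}+\Big(2\log2-\frac{\pi^2}{12}\Big)+\Big(\frac32-2\log2\Big)=\frac32.\qedhere
\]
\end{proof}

\noindent{\bf Step 4:} The correctors at the edge of the barrier.

Write $\mu^{3/2}\chi_j=m_j\Phi$, where $m_j$ takes values in the commutative algebra $\C+\C J$.

\begin{lemma}\label{l:leak}
We have $m_0(y_-)=O(\ell)$ and $m_1(y_-)=-\frac38\ell^2+o(\ell^2)$.
\end{lemma}

\begin{proof}
Fix a large $K$, let $y_K=y_0-K/\mu$, and let $M$ be the supremum of $|m_j|+|m_j'|$ on $[y_-,y_K]$. On this interval, \eqref{e:Phi}, \eqref{e:T}, and \eqref{e:Je2} give
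\[
-\Phi^{-2}(\Phi^2m_j')'=S_j+O\big((|\Lambda|+w)M\big),\qquad S_0=\mu^2,\quad S_1=\mu^3x(1+o(1)).
\]
By \eqref{e:trace}, \eqref{e:sinh}, and \eqref{e:defect}, the boundary values satisfy
\[
|m_j(y_K)|\le C_K,\qquad|m_j'(y_-)|\lesssim a^{1/3}(\delta^{1/4}M+\ell^{\,j+2/3}).
\]
We integrate once from $y_-$, using \eqref{e:agmon} and Lemma \ref{l:weight}. With $Y_j=\Phi^{-2}\int_{y_-}^y\Phi^2S_j$, this gives
\[
|Y_j|\lesssim\frac{\mu^2\ell^j}{\varpi},\qquad|m_j'+Y_j|\lesssim|m_j'(y_-)|e^{-c\Delta(y_-,y)}+\frac{|\Lambda|+w}{\varpi}M.
\]
On our interval, $\int\varpi^{-1}\lesssim\ell/\mu^2$ and $\int w/\varpi\lesssim e^{-cK}$. A second integration therefore gives
\[
M\lesssim C_K+\ell^{j+1}+(e^{-cK}+o(1))M.
\]
Hence $M\lesssim\ell^{j+1}$ eventually, with a constant independent of $K$. This proves the first claim, and shows that
\[
m_1(y_-)=\int_{y_-}^{y_K}Y_1+O(e^{-cK}\ell^2)+o(\ell^2).
\]
Use the variable $t=V/\mu^2\in(0,1)$. For fixed $t$ we have $x\sim-(1-t)\mu^2/a$, and Lemma \ref{l:growth} gives $g\sim\mu\sqrt t$ within any distance $O(1/\mu)$ of that point. Thus $Y_1\sim\mu^2x/(2\sqrt t)$. By dominated convergence and \eqref{e:mu},
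\[
\int_{y_-}^{y_K}Y_1\sim-\Big(\frac{\mu^3}a\Big)^2\int_0^1\frac{1-t}{2\sqrt t}\,dt\sim-\frac38\ell^2.
\]
Letting $K\to\infty$ finishes the proof.
\end{proof}

\noindent{\bf Step 5:} The determinant.

Let $\mathcal M_{jj'}(z)=\cB(\chi_j-U_j,U_{j'}^*)$, which is holomorphic in $z$. If $\det\mathcal M=0$, then some nontrivial combination $\psi$ of the $\chi_j-U_j$ satisfies $\cB(\psi,\cdot)=0$ on $X_0$ and on $U_0^*,U_1^*$, hence on $X$. It is nonzero, because $U_0,U_1$ span a complement of $X_0$. So zeros of $\det\mathcal M$ give eigenvalues.

By Lemma \ref{l:direct}, \eqref{e:green}, and \eqref{e:G},
\[
\mathcal M_{jj'}=\langle G_{j'},\chi_j\rangle+\chi_j\cdot\big(\dout U_{j'}^*-N_-^{\mathsf T}U_{j'}^*+O(w|U_{j'}^*|)\big)\Big|_{y_-}+o(1).
\]
For $j'=0$, \eqref{e:trace} bounds the boundary term by $C\mu^{1/2}\Gamma^{1/2}/|\Lambda|\lesssim\delta^{1/6}$. For $j'=1$, note that transposition replaces $n_0$ by $\bar n_0$, and that $(n_0-\bar n_0)J=-2\Im n_0$. By \eqref{e:edge} and \eqref{e:Gamma}, the boundary term is then
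\[
\frac\Gamma{\kappa^*}\Big(\frac{m_j\Phi\cdot\Phi}{\rho}+O(\delta^{1/4}|m_j|)\Big)\Big|_{y_-}.
\]
From \eqref{e:Gamma} and \eqref{e:laws},
\[
\frac{\ell^2\Gamma}{\kappa^*}\sim-\frac{8\pi\delta\ell^2}{a\lambda^3}\sim-\frac{3}{4\pi^2z^3}.
\]
Lemmas \ref{l:gram} and \ref{l:leak} now yield
\[
\mathcal M(z)\to\begin{pmatrix}1&0\\0&\dfrac32\Big(1+\dfrac{3}{16\pi^2z^3}\Big)\end{pmatrix},
\]
locally uniformly in $\Re z>0$. The limiting determinant has simple zeros at $z=(3/16\pi^2)^{1/3}e^{\pm i\pi/3}$, and Hurwitz's theorem gives eigenvalues satisfying \eqref{e:lambda}. Since the sequence of profiles was arbitrary, Theorem \ref{t:spectral} is proved.

\section{Nonlinear instability in $H^2$}

In this section we prove Theorem \ref{t:nonlinear}. The exponent $\sigma$ is fixed, constants may depend on $Q$, and $\|\cdot\|$ is the $L^2$ norm. From \cite{AS,HO} we use the following: each $u_0\in H^2(\Omega)$ has a unique solution in $C([-\tau,\tau];H^2)$, with $\tau$ depending only on $\|u_0\|_{H^2}$.

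\medskip
\noindent{\bf Step 1:} Differences of solutions.

If $u$ and $\tilde u$ are solutions, then $d=\tilde u-u$ solves
\begin{equation}\label{e:linear}
d_t=id_{xx}-Bd_x+\mathcal Cd,
\end{equation}
where, with $u_\theta=u+\theta(\tilde u-u)$,
\[
B=|u|^{2\sigma},\qquad\mathcal Cd=-2\sigma\tilde u_x\int_0^1|u_\theta|^{2\sigma-2}\Re(\bar u_\theta d)\,d\theta.
\]
Taking $\tilde u=u$ in the coefficients gives the linearized equation, which is solved by $u_t$. The functions $B,B_x,\mathcal C$ depend continuously in $L^\infty$ on $u,\tilde u\in W^{1,\infty}$. By Friedrichs' commutator lemma, \eqref{e:linear} is well-posed in $L^2$, and every solution in $L^\infty_tL^2_x$ satisfies
\begin{equation}\label{e:energy}
\frac{d}{dt}\|d\|^2=\int B_x|d|^2+2\Re(\bar d\,\mathcal Cd).
\end{equation}

Applied to $u_t$, this shows that a solution stays in $H^2$ as long as it is bounded in $W^{1,\infty}$. It also gives continuity of the flow in $H^2$. Indeed, if $u_n(0)\to u(0)$ in $H^2$, then \eqref{e:energy} and interpolation give $u_n\to u$ in $W^{1,\infty}$, uniformly on compact subintervals of the lifespan of $u$. The energy estimate for the difference between $\partial_tu_n$ and a spatial mollification of $u_t$ then gives $\partial_tu_n\to u_t$ in $L^2$, and so $u_n\to u$ in $H^2$.

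\medskip
\noindent{\bf Step 2:} A compactness lemma.

Normalize $u_Q$ so that $L(0)=1$. Fix a time $\tau$ before its blowup, and let $\mathcal S$ be the linearized flow around $u_Q$ from $0$ to $\tau$. Let $\Omega_n$ be the line, or circles with lengths tending to infinity. We regard a function on a circle as an element of $L^2(\R)$ by restricting it to the period centered at zero. The following is a soft form of Kato's local smoothing argument \cite{Kato}.

\begin{lemma}\label{l:compact}
Let $d_n$ solve \eqref{e:linear} on $[0,\tau]\times\Omega_n$. Assume that $B_n,\partial_xB_n,\mathcal C_n$ converge uniformly to the coefficients of the linearization around $u_Q$, and that $d_n(0)\rightharpoonup d_0$ in $L^2(\R)$. Then
\[
d_n(\tau)\rightharpoonup\mathcal Sd_0,\qquad\|d_n(\tau)-\mathcal Sd_0\|=\|d_n(0)-d_0\|+o(1).
\]
\end{lemma}

\begin{proof}
By \eqref{e:energy} and uniqueness, $d_n(t)\rightharpoonup d(t)$ for each $t$, where $d$ is the linearized solution with data $d_0$. Along a subsequence, $\int_0^\tau|d_n-d|^2dt$ converges vaguely to a finite measure $\mathfrak m$ on $\R$. We show that $\mathfrak m=0$.

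Let $f_n=(1+\partial_x)^{-1}d_n-(1+\partial_x)^{-1}d$, with the first inverse taken on $\Omega_n$. Then $f_n\to0$ boundedly and pointwise, and $\partial_xf_n=d_n-d-f_n$. Since
\[
(1+\partial_x)^{-1}(Bd_x)=Bd-(1+\partial_x)^{-1}\big((B+B_x)d\big),
\]
we have $\partial_tf_n=i\partial_x^2f_n+h_n$, where $h_n=-B\partial_xf_n+o(1)$ in $L^2_{\rm loc}$. For real $\chi\in C_c^\infty(\R)$, omitting the index $n$,
\[
\frac d{dt}\Im\int\chi\bar ff_x=\int2\chi'|f_x|^2-\tfrac12\chi'''|f|^2+2\chi\Im(\bar hf_x)-\chi'\Im(\bar fh).
\]
Integrate in time and pass to the limit. As $B$ is real, only $\int\chi'\,d\mathfrak m=0$ remains. So $\mathfrak m$ is a multiple of Lebesgue measure, and being finite, it vanishes.

Thus $d_n\to d$ in $L^2_{\rm loc}$. The limiting coefficients $B_x$ and $\mathcal C$ vanish at infinity, so \eqref{e:energy} gives $\|d_n(\tau)\|^2-\|d_n(0)\|^2\to\|d(\tau)\|^2-\|d_0\|^2$. With the weak convergence, this is the claim.
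\end{proof}

\noindent{\bf Step 3:} An invariant cone.

Let $\cU$ be the linearized flow in the variables $(s,y)$, over an interval in which $L$ decreases by the factor $e$. It is $\mathcal S$ followed by a rescaling, which multiplies $L^2$ norms by $e^{s_c}$. Lemma \ref{l:compact}, applied to weakly null sequences, shows that $\cU^*\cU-e^{2s_c}$ is compact. Hence the spectrum of $\cU$ outside the circle of radius $e^{s_c}$ consists of isolated eigenvalues of finite multiplicity. By Theorem \ref{t:spectral}, these include $e^{\lambda_\pm}$.

Choose $\varrho\in(e^2,|e^{\lambda_\pm}|)$ such that there is no spectrum of modulus $\varrho$. Let $\Pi$ be the real spectral projection for the part outside that circle. It is nonzero and has finite rank.

Let $\mathcal Y$ be the real span of $iQ$, $Q'$, and $\eps Q+yQ'$, which is the tangent space to the symmetry orbit of $Q$. We claim that $\mathcal Y\cap\operatorname{ran}\Pi=\{0\}$. By \eqref{e:profile}, $\mathcal Y$ has the basis $iQ$, $Q'$, and $Q_*=iQ''-|Q|^{2\sigma}Q'$, consisting of the modes with $\lambda=0,1,2$. Suppose that $c_0iQ+c_1Q'+c_2Q_*\in L^2$. Since $Q'\in L^2$, we get $c_0Q\in H^{-1}$, and then $c_0Q\in L^2$. By \eqref{e:tails}, $c_0=0$. The other two terms now lie in $L^2$ and are multiplied by $e$ and $e^2$ under $\cU$, so $\Pi$ annihilates them. This proves the claim.

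Both spaces have finite dimension. So there are a bounded interval $K$ and $\vartheta>0$ such that, for a fixed norm $|\cdot|$ on $\mathcal Y$,
\begin{equation}\label{e:transverse}
\|f-h\|_{L^2(K)}\ge2\vartheta(\|f\|+|h|),\qquad f\in\operatorname{ran}\Pi,\quad h\in\mathcal Y.
\end{equation}
In the manner of \cite{BJ}, we use the cone $\mathfrak C=\{d:\|(1-\Pi)d\|\le\vartheta\|\Pi d\|\}$.

Fix an integer $m$ so large that $\cU^m$ expands by at least $2\varrho^m$ on $\operatorname{ran}\Pi$, while its norm on $\ker\Pi$, and also $e^{ms_c}$, are at most $\frac12\varrho^m$. Call a time interval on which $L$ decreases by the factor $e^m$ a \emph{stage}. Consider two solutions, rescaled by the same $R_{\gamma(t)}$, which stay within $\epsilon_1$ of $Q$ in $W^{1,\infty}$ during a stage with $L\le\epsilon_1$. Let $d$ and $d^+$ be their rescaled differences at its beginning and end. Then, as $\epsilon_1\to0$,
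\[
\|\Pi d^+\|\ge2\varrho^m\|\Pi d\|-o(\|d\|),\qquad\|(1-\Pi)d^+\|\le\tfrac12\varrho^m\|(1-\Pi)d\|+o(\|d\|).
\]
To see this, take a sequence with $\epsilon_1\to0$, normalize $\|d\|=1$, and pass to a weak limit $d_0$. By Lemma \ref{l:compact}, $d=d_0+r$ and $d^+=\cU^md_0+r^+$, with $r,r^+\rightharpoonup0$ and $\|r^+\|=e^{ms_c}\|r\|+o(1)$. The remainders are asymptotically annihilated by $\Pi$ and asymptotically orthogonal to fixed vectors, which gives both inequalities.

We may therefore fix $\epsilon_1<\|Q\|_{L^\infty}$ so that
\begin{equation}\label{e:cone}
d\in\mathfrak C\quad\Longrightarrow\quad d^+\in\mathfrak C\quad\text{and}\quad\|\Pi d^+\|\ge2\|\Pi d\|.
\end{equation}

\noindent{\bf Step 4:} Proof of (i).

We choose $\epsilon_Q\ll\epsilon_2\ll\epsilon_1$, depending only on $Q$. Let $u$ satisfy \eqref{e:converge}, and put $v=R_{\gamma(t)}u$. By density, $\mathfrak C$ contains a nonzero $\varphi\in C_c^\infty$. Take $t_1>t_0$ so close to $T$ that $L+\|v-Q\|_{W^{1,\infty}}\le\epsilon_Q$ on $[t_1,T)$, and that the rescaled domain contains the support of $\varphi$. For small $\iota>0$, let $\tilde u$ be the solution for which $\tilde v=R_{\gamma(t)}\tilde u$ equals $v+\iota\varphi$ at time $t_1$. By Step 1, $\tilde u(0)\to u(0)$ in $H^2$ as $\iota\to0$.

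Suppose, for a contradiction, that $\dist_Q(\tilde u(t))\le\epsilon_Q$ for all $t\ge t_1$ in the lifespan of $\tilde u$. Put $d=\tilde v-v$, and consider a time at which
\[
\|d\|\le\epsilon_2,\qquad\|\tilde v\|_{L^\infty}\le2\|Q\|_{L^\infty}.
\]
We can write $\tilde v=R_{\gamma'}(Q+O(\epsilon_Q))$ for some $\gamma'=(L',z',\theta')$, with the error measured in $W^{1,\infty}$, and with periodic extension on the torus. The bound on $\tilde v$ bounds $L'$ from above. As $\epsilon_2,\epsilon_Q\to0$, we have $\tilde v\to Q$ in $L^2_{\rm loc}$, which rules out $L'\to0$ and $|z'|\to\infty$. Since only the identity fixes $Q$, $\gamma'$ must tend to the identity. So $\tilde v$ is within $\epsilon_1$ of $Q$ in $W^{1,\infty}$. By continuity in time, this remains true, and $\tilde u$ continues to exist, as long as $t<T$ and $\|d\|\le\epsilon_2$.

On $K$, Taylor expansion in $\gamma'$ gives $d=h+O(|h|^2+\epsilon_Q)$ for some small $h\in\mathcal Y$. If $d\in\mathfrak C$, then \eqref{e:transverse} yields
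\[
2\vartheta(\|\Pi d\|+|h|)\le\vartheta\|\Pi d\|+C(|h|^2+\epsilon_Q),
\]
and hence $\|d\|\le C\epsilon_Q$.

Now start at $t_1$, where $d=\iota\varphi\in\mathfrak C$. By \eqref{e:energy} and $\epsilon_Q\ll\epsilon_2$, we have $\|d\|<\epsilon_2$ throughout the next stage. At its end, \eqref{e:cone} shows that $d\in\mathfrak C$, so again $\|d\|\le C\epsilon_Q$, while $\|\Pi d\|$ has at least doubled. Repeating this indefinitely is impossible, and (i) follows.

\medskip
\noindent{\bf Step 5:} Proof of (ii).

The $\eta_0$-lump profiles lie in a separable subspace of $W^{1,\infty}(\R)$; let $\{Q_j\}$ be a countable dense subset of them. For rational $t_0>0$ and rational $0<r<|Q_j(0)|$, let $\Sigma(j,r,t_0)$ be the set of data whose solution exists beyond $t_0$ and satisfies $\dist_{Q_j}(u(t))\le r$ from $t_0$ to the end of its lifespan.

The condition $\dist_{Q_j}(f)\le r$ is closed in $H^2$, since $r<|Q_j(0)|$ bounds the nearly optimal $L$ from below in terms of $\|f\|_{L^\infty}$. By Step 1, $\Sigma(j,r,t_0)$ is therefore relatively closed in the open set of data whose solution exists beyond $t_0$. So its non-interior points form a nowhere dense set.

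Let $u$ blow up with an $\eta_0$-lump profile $Q$, and recall that $Q(0)\ne0$. Choose $r$ and $j$ with $\|Q-Q_j\|_{W^{1,\infty}}<r<\frac12\min(\epsilon_Q,|Q(0)|)$. Then $u(0)\in\Sigma(j,r,t_0)$ for some $t_0$, and by (i) it is not an interior point. All such data therefore lie in a countable union of nowhere dense sets. This completes the proof of Theorem \ref{t:nonlinear}.

\section{Discussion}

We have shown that the self-similar singularity emerging from the lump soliton is unstable and nongeneric for $\sigma$ near one. In particular, the stability theorems of \cite{MRS,Li,Lan} have no counterpart for this branch of profiles.

\subsection{Remarks on the Mechanism}

The following explanation is heuristic, and was not used in the proofs. In self-similar variables, supercriticality feeds mass into the soliton at the rate $4\pi a\delta$, and tunneling removes it at a rate governed by $\exp(-4\mu^3/3a)$. For NLS, a similar balance is self-correcting: a faster collapse sheds more mass, and the loss of mass directly slows the collapse.

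Here the radiation leaves with almost the same wavenumber $k_0$ as the lump. Let $\mathcal H$, $\mathcal P$, and $\mathcal N$ be the energy, momentum, and mass of the soliton. The collapse rate is governed by the combination $\mathcal H-2k\mathcal P+k^2\mathcal N$, where $k$ is the current wavenumber, which grows as the collapse proceeds. A unit of radiated mass lowers this quantity by $(k-k_0)^2$. At the moment of emission, this changes neither its value nor its first derivative in $k$. The correction thus acts through two additional integrations, and a deviation $Y$ of the collapse rate obeys $Y'''=-CY$ rather than $Y'=-CY$. Two cube roots of $-C$ have positive real part, which accounts for the factors $e^{\pm i\pi/3}$ in \eqref{e:lambda}.

\subsection{Remaining Questions}

We have not proved that the lump profile is unique for each $\sigma$, although our results apply to every such profile. Nor have we shown that $\lambda_\pm$ are its only unstable eigenvalues apart from the symmetries. Profiles outside the class \eqref{e:class}, and singularities which are not self-similar, are not addressed.

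Theorem \ref{t:nonlinear} does not say what a solution does after it leaves the profile. The mechanism above suggests that the oscillations grow until the collapse rate changes sign. We conjecture that, for $\sigma$ near one, generic solutions starting near the lump are global. On the other hand, the simulations of \cite{LSS} give good evidence of stability at $\sigma=2$. We therefore also conjecture that the pair $\lambda_\pm$ crosses the imaginary axis at some exponent between $1$ and $2$.

\end{document}
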